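\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}

\title{Massively Parallel Expander Decomposition in $O(\log\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the massively parallel computation (MPC) model with $n^{\delta}$ memory per
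machine, the components of a graph can be found in $O(\log\log n)$ rounds if
they are promised to be expanders. Every graph satisfies this promise after a
small fraction of its edges is deleted. Finding those edges is the
\emph{expander decomposition} problem, a basic tool of modern graph algorithms.
The known parallel algorithms for it give polylogarithmically many MPC rounds.

We show that the promise is not needed. Given any graph, our algorithm deletes
an $\eps$ fraction of the edges so that every remaining component has
conductance $\poly(\eps/\log n)$. It takes $O(\log\log n+\log(1/\eps))$ rounds,
with $n^{\delta}$ memory per machine and $m^{1+o(1)}\poly(1/\eps)$ total memory.
To our knowledge, this is the first sublogarithmic-round algorithm for the
problem in this regime. For $\eps\le 1/\log^{\Omega(1)}n$, the round bound is
optimal under the one-versus-two-cycles conjecture.

One step uses the unrestricted local computation that the model allows. A second
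algorithm uses only polynomial-time machines. For $\eps=1/\polylog n$, it takes
$O((\log\log n)^3)$ rounds and achieves conductance $(\log n)^{-O(\log\log n)}$.
\end{abstract}

\section{Introduction}

A machine in the massively parallel computation (MPC) model~\cite{KSV,GSZ,BKS}
stores polynomially many input items and may compute on them freely. For graph
problems, this power is hardest to exploit when a machine holds only $n^{\delta}$
words for a constant $\delta<1$. In that regime, even telling one $n$-cycle from
two $n/2$-cycles is conjectured to need $\Omega(\log n)$ rounds
(see~\cite{RVW,CC}).

Assadi, Sun and Weinstein~\cite{ASW} showed that well-connected inputs avoid
this barrier. If every component of a sparse graph has spectral gap at least
$\lambda$, they find the components in $O(\log\log n+\log(1/\lambda))$ rounds.
Andoni et al.~\cite{ASSWZ} concurrently gave a bound in terms of the diameter
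$D$. Behnezhad et al.~\cite{BDELM} improved both results to
$O(\log D+\log\log n)$ rounds, and Coy and Czumaj~\cite{CC} made that bound
deterministic. These algorithms benefit from good connectivity when entire
components have it. They do not locate the well-connected parts of a graph in
which such parts are joined to each other.

Such parts always exist. Any graph can be split into sets of conductance
$\Omega(\eps/\log n)$ by deleting an $\eps$ fraction of its edges~\cite{KVV}.
These \emph{expander decompositions} are the standard way to reduce a problem on
general graphs to the same problem on expanders. They underlie fast algorithms
for Laplacian systems, flows and cuts, as well as many dynamic and distributed
algorithms (see~\cite{ST,SW,CMPS}). This suggests the following question.
\begin{quote}
\emph{Can the well-connected parts of an arbitrary graph be found as quickly as
the components of a graph that is promised to be well connected?}
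\end{quote}
The parallel algorithms of Chang and Saranurak~\cite{CS20} and of Chen,
Meierhans, Probst Gutenberg and Saranurak~\cite{CMPS} give $\poly(\log n/\eps)$
MPC rounds. They find a sparse cut and recurse on its sides. The recursion can
have depth $\Omega(\log n)$, so faster cut-finding alone does not answer the
question.

\paragraph{Massively Parallel Computation Model.}
The edges are distributed arbitrarily among machines that each hold
$O(n^{\delta})$ words of $O(\log n)$ bits. In one round, every machine performs
an arbitrary computation on its data, and then sends and receives $O(n^{\delta})$
words. The total memory is the sum over all machines. We treat $\delta\in(0,1)$
as a constant and assume that $n$ is large in terms of $\delta$.

\subsection{Our Results and Techniques}

Let $G=(V,E)$ be a simple undirected graph with $n$ vertices and $m$ edges. Let
$\vol(S)$ be the sum of the degrees in $G$ of the vertices in $S$. A set
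$U\subseteq V$ is a \emph{$\phi$-expander} if
\[
|E(S,U\setminus S)|\ \ge\ \phi\cdot\min\{\vol(S),\vol(U\setminus S)\}
\qquad\text{for all }S\subseteq U.
\]
An \emph{$(\eps,\phi)$-expander decomposition} is a partition of $V$ into
$\phi$-expanders with at most $\eps m$ edges between parts. This is the strong
form of the definition, in which only edges inside a part count towards its
expansion. Throughout, we write $\Lambda:=(\log n)/\eps$.

\begin{theorem}[Main Result]\label{thm:main}
There is an absolute constant $c$ such that the following holds for all
$\eps\in[n^{-\delta/c},1/2]$. An MPC algorithm computes, with high probability,
an $(\eps,\Lambda^{-c})$-expander decomposition of any given graph.

The algorithm takes $O(\log\log n+\log(1/\eps))$ rounds. It uses $O(n^{\delta})$
memory per machine and $m^{1+o(1)}\poly(1/\eps)$ total memory.
\end{theorem}

The round bound has the same form as that of~\cite{ASW}. The spectral gap of the
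input is replaced by a parameter that we are free to choose. For
$\eps=1/\polylog n$, we obtain conductance $1/\polylog n$ in $O(\log\log n)$
rounds on every graph.

In one step of this algorithm, a machine runs an exhaustive search on a small
instance. An exponential speedup is also possible without this step.

\begin{theorem}\label{thm:poly}
There is an absolute constant $c$ such that the following holds for all
$\eps\in[2^{-\sqrt{\log n}/c},1/2]$. An MPC algorithm with polynomial-time
machines computes, with high probability, an
$(\eps,\Lambda^{-O(\log\Lambda)})$-expander decomposition of any given graph in
$O(\log^3\Lambda)$ rounds. It uses $O(n^{\delta})$ memory per machine and
$m^{1+o(1)}\Lambda^{O(\log\Lambda)}$ total memory.
\end{theorem}

Finally, Section~\ref{sec:lb} shows that $\Omega(\log(1/\eps))$ rounds are
necessary under the cycle conjecture, for every $\phi>0$. Thus the round bound
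of Theorem~\ref{thm:main} is conditionally optimal whenever
$\eps\le1/\log^{\Omega(1)}n$.

\paragraph{Techniques.}
We first split the graph, without recursion, into \emph{cells}. Random walks
from vertices of the same cell end in nearly the same distribution. A
polynomially small cell is progress, because a vertex can fall into such a cell
only a constant number of times. The large cells are few, so one machine can
decide how to group them. Our main technical contribution is a way to do this
grouping with only $O(\log\Lambda)$ exchanges between that machine and the full
graph. Each exchange halves an upper bound on the entropy of every cheap
refinement of the current grouping.

\paragraph{Remark.}
The exponent $c$ in Theorem~\ref{thm:main} is large, and we have not optimized
it. Slower algorithms achieve $\phi=\eps/\polylog n$~\cite{SW,CMPS,BJS}. Our
total memory is almost linear rather than linear. For constant $\eps$, we do not
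know whether $\log\log n$ rounds are needed.

\subsection{Further Related Work}

{\L}\k{a}cki, Mitrovi\'c, Onak and Sankowski~\cite{LMOS} extended the random
walk sampler of~\cite{ASW} to general graphs and applied it to PageRank and to
testing expansion. Kapralov, Lattanzi, Nouri and Tardos~\cite{KLNT} find one
low-conductance set near a seed vertex in $\poly(\log\log n)$ rounds. Li, Peng
and Zhu~\cite{LPZ} recover the clusters of a stochastic block model in MPC.

We use several known ideas. Sweeps over personalized PageRank are due to
Andersen, Chung and Lang~\cite{ACL}. Sets that expand only through the ambient
graph go back to Spielman and Teng~\cite{ST}, and Saranurak and Wang~\cite{SW}
trim such sets to true expanders. Bounding the smoothness of walk distributions
by their entropy is standard in probability~\cite{BDKY}. Our cells are computed
by subsampling at geometric rates~\cite{IW} and rounding projections to a
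randomly shifted grid~\cite{DIIM}. Decreasing sequences of cut thresholds appear
in~\cite{CS19}, and entropy increments are familiar from regularity
lemmas~\cite{Tao}.

\section{Preliminaries}

\paragraph{Notation.}
We write $d_x$ for the degree of $x$ in $G$ and $E(C)$ for the set of edges
inside $C$. A single vertex is a $\phi$-expander for every $\phi$, so we may
assume that $G$ has no isolated vertices. Logarithms are base two unless written
$\ln$. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for
a constant $c$ of our choice. All other parameters are at least $1/\poly(n)$, so
we ignore these failure events when bounding expectations. For the same reason,
$O(\log n)$ bits of precision suffice for all real numbers.

\paragraph{Sort and search in the MPC model.}
Sorting, looking up a value by its key, and summing values with the same key
take $O(1)$ rounds and linear total memory~\cite{GSZ}. We describe each procedure
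for one vertex set $C$. It runs on all sets of a disjoint family at once, and our
memory bounds refer to the whole family.

\subsection{Random Walks on Vertex Sets}

Let $C\subseteq V$ and $\alpha\in[1/n,1/2]$. An \emph{$\alpha$-walk in $C$} is a
random sequence $X_0,\dots,X_\tau$. Before each step, it stops with probability
$\alpha$. To take a step, it picks a uniformly random edge of $G$ at the current
vertex. It crosses that edge if the other endpoint is in $C$, and stays in place
otherwise.

Let $P$ be the transition matrix of one step. Let
$R(x,y):=\Pr(X_\tau=y\mid X_0=x)$, let $R_x$ be the row of $x$, and let
$R(x,S):=\sum_{y\in S}R(x,y)$. Put $\pi(x):=d_x/\vol(C)$. The walk is
\emph{stationary} if $X_0\sim\pi$. We use three standard facts.
\begin{itemize}
\item[(F1)] After a stopping time, the rest of the walk is a fresh
$\alpha$-walk. Also $R=\alpha I+(1-\alpha)PR$, so $u=Rz$ satisfies
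$(1-\alpha)(u-Pu)=\alpha(z-u)$.
\item[(F2)] A stationary walk has the same law as its reversal. It crosses a
given edge in a given direction at most $1/(\alpha\vol(C))$ times in expectation.
\item[(F3)] $P$ is self-adjoint on $\ell_2(\pi)$, and
$\langle h,(I-P)h\rangle_\pi=\frac1{\vol(C)}\sum_{xy\in E(C)}(h(x)-h(y))^2$.
An eigenvalue $\lambda$ of $P$ gives the eigenvalue
$\alpha/(1-(1-\alpha)\lambda)$ of $R$. Hence $R\succeq0$ and
$I-R\preceq(I-P)/\alpha$.
\end{itemize}
The next two primitives use known methods. Their proofs are in
Appendix~\ref{app}.

\begin{proposition}[Sampling; cf.~\cite{ASW,LMOS}]\label{prop:walks}
For $k\le\poly(n)$, we can sample $kd_x$ mutually independent $\alpha$-walks
from every $x\in C$, up to total variation error $1/\poly(n)$. This takes
$O(\log\log n+\log(1/\alpha))$ rounds and $mk\poly(\log n/\alpha)$ total memory.
\end{proposition}

Consider an event that is determined by labels stored at the vertices of a walk.
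Using a fresh batch with $k=O(\xi^{-2}\log n)$, every vertex can estimate its
probability within $\pm\xi$, w.h.p. For the events we use, this takes $O(1)$
rounds once the batch is available.

\begin{proposition}[PageRank; cf.~\cite{Halton}]\label{prop:ppr}
Given $z\in[-2n,2n]^C$, we can compute every entry of $Rz$ within $\pm n^{-10}$,
w.h.p. This takes $O(\log\log n+\log(1/\alpha))$ rounds and
$m^{1+o(1)}\poly(1/\alpha)$ total memory.
\end{proposition}

\subsection{Sweeping and Voting}

In the next two propositions, $C$ is partitioned into \emph{regions}. The walks
are still $\alpha$-walks in $C$, so they may leave the region in which they
start.

\begin{proposition}[Sweeping]\label{prop:sweep}
Let $S\subseteq C$. Let $f(x)$ be the probability that the walk from $x$ never
leaves its region and ends in $S$. Fix $\tilde f$ with
$\|\tilde f-f\|_\infty\le\sqrt\alpha$. Draw $\theta$ uniformly from
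$[\theta_0,2\theta_0]$, and let $W_1,W_2,\dots$ be the intersections of
$\{\tilde f\ge\theta\}$ with the regions. The expected number of edges of $E(C)$
that leave some $W_i$ is at most $4\sqrt\alpha\vol(C)/\theta_0$.
\end{proposition}
\begin{proof}
We may assume that $\sqrt\alpha\le\theta_0/4$. Let $P'$ be $P$ with all entries
between different regions set to zero. Then $f=\alpha\one_S+(1-\alpha)P'f$.
Splitting $E(C)$ into edges inside regions and edges between regions gives
\begin{align*}
\sum_{\text{inside}}(f(x)-f(y))^2+\sum_{\text{between}}(f(x)^2+f(y)^2)
&=\sum_x d_xf(x)(f-P'f)(x)\\
&=\frac{\alpha}{1-\alpha}\sum_xd_xf(x)(\one_S-f)(x)\le\frac{\alpha\vol(C)}2 .
\end{align*}
Every vertex of $W_i$ has $f\ge\theta_0/2$. So at most $2\alpha\vol(C)/\theta_0^2$
edges between regions touch some $W_i$. An edge inside a region is separated by
$\theta$ with probability at most $(|f(x)-f(y)|+2\sqrt\alpha)/\theta_0$. By
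Cauchy--Schwarz, these probabilities sum to at most
$1.5\sqrt\alpha\vol(C)/\theta_0$.
\end{proof}

Now suppose that some vertices carry a label, called their \emph{target}. A walk
\emph{scores} $\ell$ if it never leaves its region and ends at a vertex with
target $\ell$. Let $f(x,\ell)$ be the probability that the walk from $x$ scores
$\ell$. The \emph{error} of a labeling $b$ of $C$ is the probability that a
stationary walk scores a label other than $b(X_0)$. The least possible error is
\begin{equation}\label{eq:err}
e=\sum_x\pi(x)\Big(\sum_\ell f(x,\ell)-\max_\ell f(x,\ell)\Big).
\end{equation}
A nearly optimal labeling is correct along entire walks, with a loss that does
not depend on their length.

\begin{proposition}[Voting]\label{prop:vote}
Suppose that $f(x,b(x))\ge\max_\ell f(x,\ell)-\xi$ for all $x$. The probability
that a stationary walk scores some $\ell$ and visits a vertex $y$ with
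$b(y)\ne\ell$ is at most $2e+3\xi$.
\end{proposition}
\begin{proof}
Let $A$ be the event that the walk scores a label other than $b(X_0)$. Then
$\Pr(A)\le e+\xi$. It remains to bound the event $A'$ that the walk scores
$b(X_0)$ and visits a vertex with a different label.

Condition on the walk up to the first vertex $y$ with $b(y)\ne b(X_0)$. If it
has already left its region, it cannot score. Otherwise, by (F1), $A'$ has
conditional probability $f(y,b(X_0))\le f(y,b(y))+\xi$. The event $A$ has
conditional probability at least $f(y,b(y))$. Hence $\Pr(A')\le\Pr(A)+\xi$.
\end{proof}

\section{Technical Overview of Our Algorithm}

The algorithm has $O(1/\delta)$ phases. A phase treats each unfinished vertex
set $C$ in three steps.

\paragraph{Step 1: Cells.}
For most edges $xy$, the distributions $R_x$ and $R_y$ are close. We can
therefore split $C$ into cells of small $\ell_1$-diameter while cutting few
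edges. Cells with less than an $n^{-\delta/2}$ fraction of the volume are left
for the next phase. A large cell need not be an expander, because the walks that
connect its vertices may pass through other cells.

\paragraph{Step 2: Grouping.}
We group the large cells into regions that admit essentially no further cheap
split. The difficulty is that a cut destroys walks, and this may expose new
sparse cuts. Repeating until none remains could take $\Omega(\log n)$ steps.

Instead, we maintain a bound $g$ on the entropy of any refinement of cost at
most $\rho$. One machine tests whether some refinement of cost about $\rho/32$
has entropy at least $g/2$. If none does, the bound $g/2$ holds at the lower
cost. If one does, we apply it, and at most $g/2$ entropy remains. The voting
proposition shows that applying a refinement destroys only a constant times its
cost in walks. So $O(\log\Lambda)$ halvings lose only a $\poly(\Lambda)$ factor
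in $\rho$.

\paragraph{Step 3: Extraction.}
We compute cells again inside each region, using much longer walks. This split
is cheap, so by Step~2 a single new cell $K$ holds almost all of the large-cell
volume of a typical region. We then take all vertices whose walks have a
noticeable chance of ending in $K$. This set is an expander and has a small
boundary.

\section{Step 1: Cells}

\begin{lemma}\label{lem:cells}
Given $C$, $\alpha$ and $\eta\in[1/n,1]$, an MPC algorithm partitions $C$ into
\emph{$(\alpha,\eta)$-cells} with the following properties.
\begin{enumerate}
\item W.h.p., $\|R_x-R_y\|_1\le\eta$ whenever $x$ and $y$ share a cell.
\item The expected number of edges between cells is
$O(\sqrt\alpha\log^4n/\eta)\cdot\vol(C)$.
\item For every $\alpha_0\in[\alpha,1/2]$, the two ends of an independent
stationary $\alpha_0$-walk lie in different cells with probability
$O(\sqrt{\alpha/\alpha_0}\log^4n/\eta)$.
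\end{enumerate}
It takes $O(\log\log n+\log(1/\alpha))$ rounds and $m^{1+o(1)}\poly(1/\alpha)$
total memory.
\end{lemma}

\subsection*{Smoothness of Walk Distributions}

\begin{claim}\label{clm:smooth}
We have $\sum_{xy\in E(C)}\|R_x-R_y\|_1\le\sqrt{\alpha\ln n}\,\vol(C)$. For a
stationary $\alpha_0$-walk, we have
$\Ex\|R_{X_0}-R_{X_\tau}\|_1\le2\sqrt{(\alpha/\alpha_0)\ln n}$.
\end{claim}
\begin{proof}
Fix $w\in C$ and let $u:=R(\cdot,w)$. This function is positive on the component
of $w$ in $G[C]$ and zero elsewhere. The sums in the next display are over that
component. We use $(a-b)(\ln a-\ln b)\ge4(\sqrt a-\sqrt b)^2$, then (F1), and
then $u(w)\le1$:
\begin{align*}
4\sum_{xy}\big(\sqrt{u(x)}-\sqrt{u(y)}\big)^2
&\le\sum_xd_x(u-Pu)(x)\ln u(x)\\
&=\frac\alpha{1-\alpha}\sum_xd_x(\one_w-u)(x)\ln u(x)
\le2\alpha\sum_xd_xu(x)\ln\frac1{u(x)}.
\end{align*}
Sum over $w$. Each $R_x$ has entropy at most $\ln n$, so the vectors
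$h(x):=(\sqrt{R(x,w)})_w$ satisfy
\[
\sum_{xy\in E(C)}\|h(x)-h(y)\|_2^2\le\tfrac\alpha2\vol(C)\ln n .
\]
Applying (F3) for $\alpha_0$ to each coordinate gives
$\Ex\|h(X_0)-h(X_\tau)\|_2^2\le(\alpha/\alpha_0)\ln n$. Both statements now
follow from $\|R_x-R_y\|_1\le2\|h(x)-h(y)\|_2$ and Cauchy--Schwarz.
\end{proof}

\subsection*{Proof of Lemma~\ref{lem:cells}}

Let $N:=1+\ln n$ and $\Delta:=\eta/(4N)$. For each
$j\in\{0,\dots,\lfloor\log n\rfloor\}$, run $O(\log n)$ independent trials in
parallel. A trial draws a vector $z$ with independent entries. Each entry is
$\pm2^j$, with a random sign, with probability $2^{-j}$, and is zero otherwise.
The trial computes $Rz$ by Proposition~\ref{prop:ppr}. It then divides the real
line into intervals of length $\Delta$ with a uniformly random offset. Two
vertices share a cell if their values share an interval in every trial. The
resource bounds are those of Proposition~\ref{prop:ppr}.

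For Part~1, let $v:=R_x-R_y$ with $\|v\|_1>\eta$. For some $i$, the $i$-th
largest entry of $|v|$ is at least $\eta/(iN)$. Choose $j$ with
$2^j\le i<2^{j+1}$. In a trial with this $j$, the vector $z$ is nonzero on one
of the $2^j$ largest entries with probability at least $1/2$. That entry
contributes at least $2\Delta$ in absolute value to $\langle v,z\rangle$. Its
sign is random, so $|\langle v,z\rangle|\ge2\Delta$ with probability at least
$1/4$ overall. Such a trial separates $x$ and $y$. A union bound over all pairs
proves Part~1.

For the other parts, note that $\Ex|z_w|=1$. So one trial separates $x$ and $y$
with probability at most $(\|R_x-R_y\|_1+2n^{-10})/\Delta$. Sum over the
$O(\log^2n)$ trials and apply Claim~\ref{clm:smooth}. \qed

\section{Step 2: Grouping}\label{sec:group}

This step has an accuracy parameter $\beta\in[1/\Lambda,1/2]$. We collect the
remaining parameters here:
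\begin{equation}\label{eq:par}
J:=\Big\lceil\log\frac{\log n}{\beta}\Big\rceil,\qquad
g_j:=2^{-j}\log n,\qquad \rho_j:=32^{-j}\beta,\qquad
\sigma:=\frac{\rho_J}{8(J+1)^2},\qquad \xi:=\sigma\rho_J .
\end{equation}
Thus $J=O(\log\Lambda)$, $g_J\le\beta$ and $\xi\ge\Lambda^{-O(1)}$.

\begin{lemma}\label{lem:group}
Let $\alpha\le(\beta\xi/100)^2$. Let $\cL$ be a family of at most $n^{\delta/2}$
disjoint subsets of $C$, called cells, with union $L$. Suppose that
$\|R_x-R_y\|_1\le\sigma$ whenever $x$ and $y$ share a cell. An MPC algorithm
finds disjoint sets $W_1,W_2,\ldots\subseteq C$ with the following properties.
\begin{enumerate}
\item In expectation, at most $\beta\vol(C)$ edges of $E(C)$ leave these sets.
\item W.h.p., the following holds for every partition of the sets $W_i$ into
\emph{pieces} that cuts at most $(\alpha\xi/16)\vol(C)$ edges inside them. One
can choose at most one piece in each $W_i$ so that the part of $L$ outside the
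chosen pieces has $\pi$-measure at most $3\beta$.
\end{enumerate}
It takes $O(\log(1/\alpha))$ rounds and $m\poly(1/\alpha)$ total memory,
provided that $\Lambda$ is at most a sufficiently small power of $n^{\delta}$.
\end{lemma}

If $\cL$ is empty, we return no sets. In the rest of this section, ``the walk''
is a stationary $\alpha$-walk in $C$. Its law never changes, so we sample all
batches of walks at the start and use a fresh batch for each estimate.

\subsection*{States and Proposals}

The algorithm passes through states $j=0,\dots,J$. State $j$ gives a name
$a_j(K)$ to every cell and a name $r_j(x)$ to every vertex of $C$. It also marks
some cells as \emph{active}. The regions are the classes of $r_j$. A vertex need
not have the same name as its cell. In state $0$, all names are equal and all
cells are active.

A walk \emph{survives} in state $j$ if it ends in an active cell $K$ and every
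vertex $x$ on it has $r_j(x)=a_j(K)$.

A \emph{proposal} $(a,B)$ consists of a labeling $a$ of the cells and a set $B$
of cells to discard. Let $\pi(B)$ be the total measure of these cells. Define
\[
\cost_j(a,B):=\pi(B)+\frac1\sigma\min_b
\Pr\big(\text{the walk survives, ends in a cell $K\notin B$, and }
b(X_0)\ne a(K)\big),
\]
where $b$ ranges over labelings of $C$. The minimum is the quantity $e$
of~\eqref{eq:err} for the following targets. A vertex $y$ of an active cell
$K\notin B$ has target $a(K)$ if $r_j(y)=a_j(K)$, and no other vertex has a
target.

For labelings $a$ and $a'$ of the cells, let $[K]_{a'}$ be the union of the
cells that agree with $K$ under $a'$. Let $[K]_{a,a'}$ be the union of those
that agree with $K$ under both labelings. Put
\[
H(a\mid a'):=\sum_{K\in\cL}\pi(K)\log\frac{\pi([K]_{a'})}{\pi([K]_{a,a'})}.
\]
This is $\pi(L)$ times a conditional Shannon entropy. It is at most $\log n$ and
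obeys the chain rule. We maintain two invariants, both of which hold for $j=0$.
\begin{itemize}
\item[(I)] For each active cell $K$, the walk survives and ends in $K$ with
probability at least $(1-j\sigma)\pi(K)$. The inactive cells have total measure
at most $21\sum_{i=1}^j\rho_i\le\beta$.
\item[(II)] Every proposal with $\cost_j(a,B)\le\rho_j$ has
$H(a\mid a_j)\le g_j$.
\end{itemize}

\begin{claim}\label{clm:sample}
In $O(1)$ rounds, one machine can obtain $|\cL|\poly(\Lambda)$ words that
w.h.p.\ determine $\cost_j(a,B)$ within $\pm\rho_J$ for all proposals at once.
\end{claim}
\begin{proof}
A \emph{bundle} at $x$ is a set of $k:=\lceil4/\xi^2\rceil$ walks from $x$. It
records which of them survive and the cells in which they end. Every vertex $x$
forms $qd_x$ bundles, where $q=O(\xi^{-2}\log n)$. Each bundle is sent to the
machine independently with probability $|\cL|/\vol(C)$. W.h.p., the machine
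receives $O(s)$ bundles, where $s:=q|\cL|$. It also receives all values $\pi(K)$.

Fix a proposal. For a bundle at $x$, let $\hat f(\ell)$ be the fraction of its
walks that score $\ell$. Put
$T:=\sum_\ell\hat f(\ell)-\max_\ell\hat f(\ell)\in[0,1]$. We have
\[
\Ex\max_\ell|\hat f(\ell)-f(x,\ell)|\le
\Big(\sum_\ell\operatorname{Var}\hat f(\ell)\Big)^{1/2}\le k^{-1/2}\le\xi/2 .
\]
So the sum of $T$ over the received bundles, divided by $s$, has mean within
$\xi/2$ of~\eqref{eq:err}. By the Chernoff bound, it deviates from its mean by
more than $\xi/2$ with probability at most $2\exp(-\xi^2s/12)$. Up to renaming
labels, there are at most $(2n)^{|\cL|}$ proposals. By a union bound, all costs
are estimated within $\xi/\sigma=\rho_J$.
\end{proof}

When there are many sets $C$, their samples are packed onto machines by sorting.
The samples have total size $m\poly(\Lambda)$.

\subsection*{Halving the Entropy}

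\begin{center}\fbox{\begin{minipage}{0.93\textwidth}
\textsf{Halve}. An algorithm for moving from state $j$ to state $j+1$.
\begin{enumerate}
\item The machine of Claim~\ref{clm:sample} searches all proposals for one,
$(a^*,B^*)$, with estimated cost at most $2\rho_{j+1}$ and
$H(a^*\mid a_j)\ge g_j/2$. If there is none, keep the state unchanged and stop.
\item Every vertex $x$ picks a label $b^*(x)$ that its walk is most likely to
score under $(a^*,B^*)$, up to additive error $\xi$. Set
$a_{j+1}:=(a_j,a^*)$ and $r_{j+1}:=(r_j,b^*)$.
\item Call a walk \emph{damaged} if it survives in state $j$, ends in a cell
$K\notin B^*$, and visits a vertex $x$ with $b^*(x)\ne a^*(K)$. Let $D(K)$ be
the probability that the walk is damaged and ends in $K$. Estimate $D(K)/\pi(K)$
within $\pm\sigma/4$.
\item Deactivate the cells of $B^*$ and the cells whose estimate exceeds
$3\sigma/4$.
\end{enumerate}
\end{minipage}}\end{center}

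By (F2), the estimate in Line~3 can be made by reversing walks that start in
$K$. Pairs of names are renumbered by sorting. So \textsf{Halve} takes $O(1)$
rounds. Line~1 is the only superpolynomial computation in this paper.

\begin{claim}
W.h.p., \textsf{Halve} preserves \textnormal{(I)} and \textnormal{(II)}.
\end{claim}
\begin{proof}
Suppose that Line~1 finds nothing. A proposal of cost at most $\rho_{j+1}$ has
estimated cost at most $2\rho_{j+1}$. It therefore has
$H(a\mid a_j)<g_j/2=g_{j+1}$, and both invariants hold.

Otherwise, $\cost_j(a^*,B^*)\le3\rho_{j+1}$. By Proposition~\ref{prop:vote},
\begin{equation}\label{eq:damage}
\sum_KD(K)\le2\cdot3\sigma\rho_{j+1}+3\xi\le9\sigma\rho_{j+1}.
\end{equation}
A cell that is deactivated because of its estimate has $D(K)\ge\sigma\pi(K)/2$.
So the set $B'$ of newly inactive cells satisfies
\[
\pi(B')\le3\rho_{j+1}+18\rho_{j+1}=21\rho_{j+1}.
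\]
A cell that stays active has $D(K)\le\sigma\pi(K)$. A walk that ends in such a
cell survives in state $j+1$ exactly when it survives in state $j$ and is not
damaged. This proves (I).

For (II), let $\cost_{j+1}(a,B)\le\rho_{j+1}$, with the minimum attained at $b$.
In state $j$, consider the proposal $((a,a^*),B\cup B')$ and the vertex labeling
$(b,b^*)$. Every walk counted in its cost is either damaged or is counted in
$\cost_{j+1}(a,B)$. By~\eqref{eq:damage},
\[
\cost_j\big((a,a^*),B\cup B'\big)\le\rho_{j+1}+21\rho_{j+1}+9\rho_{j+1}\le\rho_j .
\]
Invariant (II) for state $j$ and the chain rule now give
\[
H(a\mid a_{j+1})=H\big((a,a^*)\mid a_j\big)-H(a^*\mid a_j)
\le g_j-g_j/2=g_{j+1}. \qedhere
\]
\end{proof}

\subsection*{Proof of Lemma~\ref{lem:group}}

Run \textsf{Halve} $J$ times. Let $f(x)$ be the probability that the walk from
$x$ survives in state $J$, and estimate it within $\pm\sqrt\alpha$. This
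function has the form required by Proposition~\ref{prop:sweep}. Apply that
proposition with $\theta_0:=\xi/24$ and return the resulting sets $W_i$. Part~1
holds because $4\sqrt\alpha/\theta_0\le\beta$. The resource bounds follow from
Proposition~\ref{prop:walks} and Claim~\ref{clm:sample}.

For Part~2, fix a partition into pieces as in the statement. We turn it into a
cheap proposal. Call a walk \emph{good} if it survives and lies within one
piece. Every vertex outside $\bigcup_iW_i$ has $f\le3\theta_0$. By (F1), the
walk survives and visits such a vertex with probability at most $3\theta_0=\xi/8$.
By (F2), it crosses an edge that is cut inside some $W_i$ with probability at
most $\xi/8$. A surviving walk stays in one region, so
\begin{equation}\label{eq:notgood}
\Pr(\text{the walk survives and is not good})\le\xi/4 .
\end{equation}
Let $B$ consist of the active cells $K$ for which the walks counted
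in~\eqref{eq:notgood} that end in $K$ have probability more than $\sigma\pi(K)$.
Then $\pi(B)\le\rho_J/4$.

Put $\kappa:=(J+1)\sigma$ and $p(y):=\Pr(\text{good}\mid X_\tau=y)$. Fix an
active cell $K\notin B$. By (I), the $\pi$-average of $p$ over $K$ is at least
$1-\kappa$. Pick $y_K\in K$ with $p(y_K)\ge1-\kappa$, and let $a(K)$ be the
piece that contains $y_K$. This piece lies in the region named $a_J(K)$.

By (F2), given $X_\tau=y$, the vertex $X_0$ has distribution $R_y$. Hence
$R(y_K,a(K))\ge1-\kappa$. Since $K$ has $\ell_1$-diameter at most $\sigma$,
\[
R(y,a(K))\ge1-2\kappa\qquad\text{for all }y\in K.
\]
Call $y\in K$ a \emph{stray} if $y\notin a(K)$. A good walk that ends at a stray
starts outside $a(K)$. So a stray has $p(y)\le2\kappa\le1/2$. Because the
average of $p$ is at least $1-\kappa$, the strays of $K$ have measure at most
$2\kappa\,\pi(K)$. Summing over $K$, the walk is good and ends at a stray with
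probability at most $4\kappa^2$.

Set $a(K):=\bot$ for all other cells. Let $b(x)$ be the piece of $x$, or $\bot$
if there is none. A walk counted in the cost of $(a,B)$ under $b$ either is not
good or ends at a stray. By~\eqref{eq:par},
\[
\cost_J(a,B)\le\frac{\rho_J}4+\frac{\xi/4+4\kappa^2}{\sigma}
=\frac{\rho_J}2+4(J+1)^2\sigma=\rho_J .
\]
Invariant (II) gives $H(a\mid a_J)\le\beta$.

Within each class of $a_J$, choose the $a$-label of largest measure. Unless it
is $\bot$, this label is a piece in the region of that name. A cell $K$ with any
other label contributes at least $\pi(K)$ to $H(a\mid a_J)$, so these cells have
total measure at most $\beta$. Every other vertex of $L$ that is missed lies in
an inactive cell, lies in a cell of $B$, or is a stray. The total measure missed
is at most $\beta+\beta+\rho_J/4+2\kappa\le3\beta$. \qed

\section{Step 3: Extraction}

\begin{lemma}\label{lem:extract}
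Let $\beta\ge1/n$. Let $K\subseteq C$ satisfy $\pi(K)\ge\beta$ and
$\|R_x-R_y\|_1\le\beta/8$ for all $x,y\in K$. An MPC algorithm finds a set $U$
with the following properties.
\begin{enumerate}
\item W.h.p., $K\subseteq U\subseteq C$ and $U$ is an
$(\alpha\beta^2/320)$-expander.
\item $\Ex|E(U,C\setminus U)|\le128\sqrt\alpha\vol(C)/\beta$.
\end{enumerate}
It takes $O(\log\log n+\log(1/\alpha))$ rounds and $m^{1+o(1)}\poly(1/\alpha)$
total memory.
\end{lemma}
\begin{proof}
Let $u:=R\one_K$. Compute $\tilde u$ with error $\nu:=n^{-10}$ by
Proposition~\ref{prop:ppr}. Draw $\theta$ uniformly from $[\beta/32,\beta/16]$
and return $U:=\{\tilde u\ge\theta\}$. Part~2 is Proposition~\ref{prop:sweep}
with a single region. Note that $\nu\le\alpha\theta/6$.

The operator $R$ is positive semidefinite and fixes constant functions, so
$\langle\one_K,R\one_K\rangle_\pi\ge\pi(K)^2$. Hence some $x_0\in K$ has
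$u(x_0)\ge\beta$. Every $x\in K$ then has $u(x)\ge7\beta/8$, and so
$K\subseteq U$.

Fix $S\subseteq U$ and let $t:=|E(S,U\setminus S)|$. After exchanging the two
sides if needed, we have $\vol(K\cap S)\le\vol(K\setminus S)$. We show that
$t\ge(\alpha\beta^2/320)\vol(S)$.

\emph{The set $K$ is well connected inside $U$.}
Name the sets $K\cap S$ and $K\setminus S$ as $A_1$ and $A_2$, in an order for
which $R(x_0,A_1)\ge\beta/2$. The walk from any $x\in A_2$ ends in $A_1$ with
probability at least $3\beta/8$. By (F1), it leaves $U$ and ends in $K$ with
probability at most $\theta+\nu\le\beta/8$. So with probability at least
$\beta/4$, it crosses one of the $t$ edges from the side of $A_2$ to the side of
$A_1$. By (F2), $\pi(A_2)\beta/4\le t/(\alpha\vol(C))$. Therefore
\begin{equation}\label{eq:core}
\alpha\vol(K\cap S)\le\alpha\vol(A_2)\le4t/\beta .
\end{equation}

\emph{The rest of $U$ is well connected to $K$.}
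By (F1), $\alpha(u-\one_K)=(1-\alpha)(Pu-u)$. Multiply by $d_x$ and sum over
$x\in S$. Edges inside $S$ cancel, and we get
\[
\alpha\big((\theta-\nu)\vol(S)-\vol(K\cap S)\big)
\le(1-\alpha)\sum_{\substack{xy\in E(C)\\x\in S,\ y\notin S}}(u(y)-u(x))
\le t+2\nu\vol(S).
\]
In the last step, a term is at most $1$ if $y\in U$ and at most $2\nu$ if
$y\notin U$. Using $\nu\le\alpha\theta/6$ and~\eqref{eq:core},
\[
\tfrac12\alpha\theta\vol(S)\le t+\alpha\vol(K\cap S)\le5t/\beta .
\]
Since $\theta\ge\beta/32$, this proves Part~1.
\end{proof}

\section{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F:=\lceil4/\delta\rceil$ and $\beta:=\eps/(64F)$. Define $\sigma$ and $\xi$
by~\eqref{eq:par}. For a small absolute constant $c_0$, put
\[
\alpha:=c_0\Big(\frac{\beta\xi}{\log^4n}\Big)^2,\qquad
\psi:=\frac{\alpha\xi}{16},\qquad
\alpha':=c_0\Big(\frac{\beta^2\psi}{\log^4n}\Big)^2 .
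\]
All these parameters are at least $\Lambda^{-O(1)}$, with absolute exponents.
So the range conditions of our lemmas hold if $c$ is large enough. We start with
$V$ as the only unfinished set and run $F$ phases.

\begin{center}\fbox{\begin{minipage}{0.93\textwidth}
\textsf{Phase}. Run the following on every unfinished set $C$ in parallel.
\begin{enumerate}
\item Split $C$ into $(\alpha,\sigma)$-cells. Let $\cL$ be the family of cells
of measure at least $n^{-\delta/2}$, and let $L$ be their union.
\item Apply Lemma~\ref{lem:group} to obtain $W_1,W_2,\dots$.
\item Using walks in $W_i$, split each $W_i$ into $(\alpha',\beta/8)$-cells,
called pieces. Let $K_i$ be the piece that maximizes $\vol(K_i\cap L)$. If
$\vol(K_i)\ge\beta\vol(W_i)$, apply Lemma~\ref{lem:extract} to
$K_i\subseteq W_i$ with parameter $\alpha'$, and output the resulting set $U_i$.
\item Output each vertex of $L\setminus\bigcup_iU_i$ as a singleton. For each
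cell $K\notin\cL$ from Line~1, pass $K\setminus\bigcup_iU_i$ to the next phase
if it is nonempty.
\end{enumerate}
\end{minipage}}\end{center}

\emph{Termination and expansion.}
Each phase reduces the volume of an unfinished set by a factor of at least
$n^{\delta/2}$. Since $\vol(V)<n^2$, no set remains after $F$ phases. By
Lemmas~\ref{lem:cells} and~\ref{lem:extract}, w.h.p.\ every output set is a
$\phi$-expander for $\phi=\alpha'\beta^2/320\ge\Lambda^{-O(1)}$.

\emph{Singletons.}
Fix $C$. By Lemma~\ref{lem:cells}, the pieces cut at most $\beta\psi\vol(C)$
edges inside the sets $W_i$ in expectation. With probability at least $1-\beta$,
they cut at most $\psi\vol(C)$ edges. In that case, Lemma~\ref{lem:group} shows
that the pieces $K_i$ miss at most $3\beta\vol(C)$ of the volume of $L$. The
pieces $K_i$ that fail the test in Line~3 have total volume at most
$\beta\vol(C)$. Every other $K_i$ is contained in $U_i$. So the singletons have
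expected volume at most $5\beta\vol(C)$.

\emph{Cut edges.}
Consider an edge of $E(C)$ that is cut in this phase and does not touch a
singleton. It joins two cells of Line~1, or leaves some $W_i$, or joins $U_i$ to
$W_i\setminus U_i$. By Lemmas~\ref{lem:cells}, \ref{lem:group}
and~\ref{lem:extract}, each of these three kinds contributes at most
$\beta\vol(C)$ edges in expectation. Over all sets and phases, the expected
number of cut edges is at most $8\beta\cdot2m\cdot F=\eps m/4$. By Markov's
inequality, a run cuts at most $\eps m$ edges with probability at least $1/2$.
We perform $O(\log n)$ runs in parallel and keep the one that cuts the fewest
edges.

\emph{Resources.}
Each of the $F=O(1)$ phases takes $O(\log\Lambda)$ rounds and
$m^{1+o(1)}\poly(\Lambda)$ total memory.
\end{proof}

\section{An Algorithm with Polynomial Local Computation}

To prove Theorem~\ref{thm:poly}, we halve entropy on the whole graph and replace
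the exhaustive search by Lemma~\ref{lem:cells}. Each halving now costs a factor
of $\poly(\Lambda)$ instead of a constant.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $\beta:=\eps/16$, and define $J$ and $g_j$ by~\eqref{eq:par}. Let
$\zeta:=\Lambda^{-c_1}$ for a large constant $c_1$, and let $c_2$ be a constant
that is large in terms of $c_1$.

In this proof $\pi(x)=d_x/2m$. We identify a partition of $V$ with the part of a
$\pi$-random vertex, and $H$ denotes Shannon entropy. The
\emph{$(\cP,\alpha)$-walk} starts from $\pi$ and is an $\alpha$-walk in the part
of $\cP$ that contains its start. Let $\sep(\cQ;\cP,\alpha)$ be the probability
that its two ends lie in different parts of $\cQ$. Starting from $\cP_0=\{V\}$
and $\alpha_0=1/2$, we maintain the following for all partitions $\cQ$:
\begin{equation}\label{eq:inv}
\sep(\cQ;\cP_j,\alpha_j)\le5(J-j+1)\zeta
\quad\Longrightarrow\quad H(\cQ\mid\cP_j)\le g_j+\beta .
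\end{equation}

In iteration $j<J$, let $\alpha':=\alpha_j\Lambda^{-c_2}$. Split every part of
$\cP_j$ into $(\alpha',\beta/8)$-cells, and call the resulting partition $\cK$.
By Part~3 of Lemma~\ref{lem:cells} and Markov's inequality,
$\sep(\cK;\cP_j,\alpha_j)\le\zeta$ with probability at least $1-1/(10(J+1))$.
Assume that this holds.

Every vertex votes for the cell in which its $\alpha_j$-walk is most likely to
end, up to additive error $\zeta$. Let $\cS$ be the partition by votes, which
refines $\cP_j$. Apply Proposition~\ref{prop:vote} in each part of $\cP_j$, with
one region and with cells as targets, and average over the parts. With
probability at least $1-5\zeta$, all vertices of the $(\cP_j,\alpha_j)$-walk
vote for the cell of its last vertex. There are two cases, which we distinguish
by computing volumes.

\emph{Case 1: $H(\cS\mid\cP_j)\ge g_j/2$.}
Set $\cP_{j+1}:=\cS$ and $\alpha_{j+1}:=\alpha_j$. The walk takes a first step
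with probability at least $1/2$, so at most $10\zeta m$ new edges are cut. The
old and new walks can be coupled so that they agree unless the old one moves
between parts of $\cS$. This happens with probability at most $5\zeta$. So if
$\cQ$ satisfies the hypothesis of~\eqref{eq:inv} for $j+1$, the common
refinement of $\cQ$ and $\cS$ satisfies it for $j$. The chain rule gives
$H(\cQ\mid\cS)\le g_j+\beta-g_j/2=g_{j+1}+\beta$.

\emph{Case 2: $H(\cS\mid\cP_j)<g_j/2$.}
Set $\cP_{j+1}:=\cP_j$ and $\alpha_{j+1}:=\alpha'$. Let $\cQ$ satisfy the
hypothesis of~\eqref{eq:inv} for $j+1$. Call $x$ \emph{typical} if its
$\alpha'$-walk ends in its own part of $\cQ$ with probability at least $3/4$.
The other vertices have measure at most $20J\zeta$. Two typical vertices in
different parts of $\cQ$ have $\|R_x-R_y\|_1\ge1$, so they lie in different
cells. Moreover, all but $5\zeta$ of the measure votes for its own cell. Thus
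$\cS$ predicts $\cQ$ with error probability at most $25J\zeta$. For large $c_1$,
Fano's inequality gives $H(\cQ\mid\cS)\le\beta$. Hence
\[
H(\cQ\mid\cP_{j+1})\le H(\cS\mid\cP_j)+H(\cQ\mid\cS)\le g_{j+1}+\beta .
\]

After $J$ iterations, compute $\cK$ once more in the same way.
By~\eqref{eq:inv}, $H(\cK\mid\cP_J)\le2\beta$. So the cells that hold at most
half of the volume of their part have total measure at most $2\beta$. Apply
Lemma~\ref{lem:extract} to every other cell, inside its part. Output the
resulting sets, and make all remaining vertices singletons.

The iterations cut at most $10J\zeta m\le\beta m$ edges, and the singletons
touch at most $4\beta m$ edges. Extraction cuts at most $2\beta m$ edges in
expectation, and hence at most $10\beta m$ with probability at least $4/5$.
Altogether, at most $\eps m$ edges are cut with probability at least $7/10$. We
again keep the best of $O(\log n)$ runs.

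All stopping probabilities are at least
$\Lambda^{-O(J)}=\Lambda^{-O(\log\Lambda)}\ge1/n$. This gives the stated
expansion, which holds w.h.p.\ in every run, and the stated memory. There are
$O(\log\Lambda)$ iterations, each taking $O(\log^2\Lambda)$ rounds.
\end{proof}

\section{A Conditional Lower Bound for Expander Decomposition}\label{sec:lb}

The \emph{one-versus-two-cycles conjecture} states the following
(see~\cite{RVW,CC}). With $O(n^{\delta})$ memory per machine and polynomially
many machines, distinguishing one $n$-cycle from two $n/2$-cycles w.h.p.\ takes
$\Omega(\log n)$ rounds. The next proof is a repeated contraction argument of
the kind used in~\cite{BDELM}.

\begin{theorem}
Assume the conjecture, and let $\eps\in[1/n,1/2]$ and $\phi>0$. Any MPC
algorithm with polynomial total memory that w.h.p.\ computes an
$(\eps,\phi)$-expander decomposition takes $\Omega(\log(1/\eps))$ rounds.
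\end{theorem}
\begin{proof}
Suppose that $r\ge1$ rounds suffice. Given one or two cycles, compute a
decomposition, contract its parts, and delete loops and duplicate edges. Add
isolated dummy vertices to keep the number of vertices equal to $n$, and leave
isolated vertices out of all contractions.

The non-isolated vertices of a $\phi$-expander induce a connected graph. So this
operation preserves the number of non-dummy components. It also multiplies the
number of edges by at most $\eps$. After $O(\log n/\log(1/\eps))$ repetitions no
edge remains, and we count the non-dummy vertices. This takes
$O(r\log n/\log(1/\eps))$ rounds in total, so $r=\Omega(\log(1/\eps))$.
\end{proof}

\appendix
\section{Omitted Proofs of the Random Walk Primitives}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:walks}]
We use the doubling method of~\cite{LMOS}. We may assume that $k$ is at least a
large multiple of $\log n$. W.h.p., all required lengths are at most
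$2^q=O(\log n/\alpha)$. So it suffices to sample walks of length $2^q$ and
truncate them at independent geometric times.

At level $i$, every vertex $x$ has $3^{q-i}kd_x$ independent walks of length
$2^i$. Level $0$ is sampled directly. To reach level $i+1$, take the first third
of the walks of every vertex. Extend each of them by a different walk from the
other two thirds at its endpoint.

By stationarity, the number of requests at $x$ has mean $3^{q-i-1}kd_x$. By the
Chernoff bound, w.h.p.\ it is at most twice this value, so no vertex runs out.
If fresh walks were supplied whenever a vertex ran out, the resulting walks
would be exactly independent. The actual process agrees with that one w.h.p.

We store one record per step of each walk, so a level takes $O(1)$ sorts. The
total memory is $O(3^qkm)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ppr}]
We apply Monte Carlo estimation to successive residuals, as in~\cite{Halton}.
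Write $\|v\|^2:=\sum_xd_xv(x)^2$ and
$k:=\lceil4\alpha^{-2}n^{1/\log\log n}\rceil$. Start with $u_0=0$. Given $u_i$,
compute
\[
r_i:=z-\alpha^{-1}\big(u_i-(1-\alpha)Pu_i\big)
\]
in $O(1)$ rounds. The error $e_i:=Rz-u_i$ satisfies $Rr_i=e_i$ and
$\|r_i\|\le2\|e_i\|/\alpha$.

Let $u_{i+1}(x)$ be $u_i(x)$ plus the average of $r_i$ over the endpoints of $k$
fresh walks from $x$. This average has mean $e_i(x)$ and variance at most
$\sum_yR(x,y)r_i(y)^2/k$. Since $\sum_xd_xR(x,y)=d_y$,
\[
\Ex\big[\|e_{i+1}\|^2\mid u_i\big]\le\|r_i\|^2/k\le n^{-1/\log\log n}\|e_i\|^2 .
\]
Initially $\|e_0\|\le\|z\|\le\poly(n)$. After $O(\log\log n)$ iterations,
Markov's inequality gives $\|e_i\|\le n^{-10}$ w.h.p. The walks for all
iterations are sampled in advance by one call to Proposition~\ref{prop:walks}.
\end{proof}

\end{document}
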